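\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{prob}[thm]{Problem}
\newcommand{\reals}{\mathbb R}
\newcommand{\nats}{\mathbb N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[The non-separable homogeneous space problem]{A homogeneous Banach space of density $\aleph_1$ that is not isomorphic to a Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a reflexive Banach space of density $\aleph_1$ that is isomorphic to each of its non-separable closed subspaces, but not to a Hilbert space. Its separable counterpart $Y$ has a symmetric basis and satisfies $E\oplus Y\cong Y$ for every closed subspace $E$. Thus a space all of whose subspaces have local unconditional structure need not be isomorphic to a Hilbert space.
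\end{abstract}

\maketitle

\section{Introduction}

Call a Banach space \emph{homogeneous} if it is isomorphic to each of its closed subspaces of the same density character. Banach \cite{B} asked whether $\ell_2$ is the only separable, infinite-dimensional example. The answer is yes, and the proof has two halves. By Gowers' dichotomy \cite{G}, every infinite-dimensional space has a subspace that either has an unconditional basis or is hereditarily indecomposable, and a space of the second kind is isomorphic to none of its proper subspaces \cite{GM}. By a theorem of Komorowski and Tomczak-Jaegermann \cite{KT1}, a space all of whose subspaces have unconditional bases contains $\ell_2$.

The first half has since been taken very far. The space of Argyros and Haydon \cite{AH} is hereditarily indecomposable and carries only scalar-plus-compact operators, even though, as an $\mathscr L_\infty$-space, it has local unconditional structure. The second half raises a question at the opposite extreme: must every non-Hilbertian space have a subspace \emph{without} unconditional structure? For unconditional bases this is recorded as open in \cite{KT1}, where the subspaces that are constructed fail even to have local unconditional structure. It was later shown \cite{KT2} that $\ell_2(X)$ has a subspace without local unconditional structure whenever $X$ is not isomorphic to a Hilbert space. In the other direction, Casazza and Kalton \cite{CK} found a non-Hilbertian Orlicz sequence space in which every subspace with an unconditional decomposition into pieces of bounded dimension has an unconditional basis. Johnson and Szankowski \cite{JS} constructed a non-Hilbertian space with a symmetric basis all of whose subspaces have the approximation property. They also constructed a second, asymptotically Hilbertian, space in which every subspace is isomorphic to a complemented one. These are the closest predecessors of the present work.

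We show that the solution of Banach's problem does not extend to density $\aleph_1$, and that hereditary local unconditional structure does not characterize Hilbert space. To each infinite set $\Gamma$ we associate a reflexive space $Y(\Gamma)$, not isomorphic to a Hilbert space, whose unit vectors form a $1$-symmetric basis. The central result, Theorem~\ref{Absorb}, is that
$$
E\oplus Y(\Gamma)\cong Y(\Gamma)\qquad\text{for every closed subspace $E$ of $Y(\Gamma)$.}
$$
In particular, every subspace of $Y(\nats)$ is isomorphic to a complemented subspace of a space with a symmetric basis, and so has local unconditional structure. We deduce that $Y(\kappa)$ is homogeneous for every cardinal $\kappa$ of uncountable cofinality (Theorem~\ref{Homog}). No set-theoretic hypothesis is needed, and we know of no earlier non-Hilbertian homogeneous space of any infinite density. We do not settle the question of \cite{KT1} in its original form: we obtain an unconditional basis for every subspace of $Y(\nats)$ whose inclusion into $\ell_2$ is not compact, but not for the others.

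The norm of $Y(\Gamma)$ measures how well a vector can be approximated, in the Euclidean norm, by vectors of controlled $\ell_1$-norm, along a very rapidly increasing sequence of scales. Given a subspace $E$, we start from the orthogonal projection onto $E$ and descend through these scales, alternately squaring a matrix and replacing it by one that is bounded on $\ell_1$. This produces contractions $C_j$. Two telescoping inequalities then describe $E$ in terms of approximate solutions of $z_j=C_jz_{j-1}$. A dilation of this recursion gives a surjection onto $E$ from a space isomorphic to $Y(\Gamma)$, and we write down a bounded right inverse for it explicitly.

\section{Background}

\subsection{Notations}
Scalars are real, subspaces are closed, and $\cong$ denotes isomorphism. We write $|x|$ and $\ip xy$ for the norm and inner product of $\ell_2(\Gamma)$, and $\|x\|_1$, $\|x\|_\infty$ for the norms of $\ell_1(\Gamma)$, $\ell_\infty(\Gamma)$. A vector $z$ is \emph{dominated} by $y$ if $|z(\gamma)|\le|y(\gamma)|$ for all $\gamma$. By keeping its $N$ largest coordinates, any $z$ can be approximated in the Euclidean norm to within $\|z\|_1/\sqrt N$.

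The operator norms of a matrix $A$ on $\ell_1$ and $\ell_2$ are $\|A\|_{1\to1}$ and $\|A\|_{2\to2}$, and its transpose is $A^*$. A \emph{positive contraction} is a symmetric matrix with $0\le A\le I$.

\subsection{Local unconditional structure}
A space $X$ has \emph{local unconditional structure} \cite{GL} if there is $\lambda$ such that the inclusion into $X$ of any finite-dimensional subspace can be written as $ba$, through a space with a $1$-unconditional basis, with $\|a\|\,\|b\|\le\lambda$. Every complemented subspace of a space with an unconditional basis has this property.

\subsection{Interpolation between $\ell_1$ and $\ell_2$}
We use a norm of the kind introduced in \cite{DFJP}. It depends on a sequence of integers $(M_j)_{j\ge1}$, on which one further requirement will be imposed in Section~\ref{Dilation}.

\begin{assump}\label{Growth}
We have $M_1\ge2$, and the numbers $M_j^+=2^{-j-1}M_{j+1}$ satisfy $M_j^+\ge M_j^2$ for all $j\ge1$.
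\end{assump}

\begin{defn}
For $y\in\ell_2(\Gamma)$ put $K_0(y)=|y|$ and
$$
K_j(y)^2=\inf\big\{|y-z|^2+M_j^{-2}\|z\|_1^2:z\in\ell_1(\Gamma)\big\}\qquad(j\ge1).
$$
The space $Y(\Gamma)$ consists of those $y$ for which
$$
\|y\|^2=\sum_{j\ge0}2^jK_j(y)^2<\infty.
$$
The space $F(\Gamma)$ consists of the sequences $c=(c_s)_{s\ge0}$ in $Y(\Gamma)$ with
$$
\|c\|^2=\sum_{s\ge0}\big(\|c_s\|^2+2^s|c_s|^2\big)<\infty .
$$
We regard $c$ as a function on $\Gamma\times\{0,1,\dots\}$, and say that it has \emph{height at most $j$} if $c_s=0$ for $s>j$.
\end{defn}

Each $K_j$ is an equivalent norm on $\ell_2(\Gamma)$, invariant under permutations and changes of sign. The infimum is attained at a vector $z$ dominated by $y$. Since $Y(\Gamma)$ is a closed subspace of an $\ell_2$-sum of reflexive spaces, it is reflexive. Since $M_j\ge2^j$, it contains the unit vectors. By dominated convergence these form a $1$-symmetric basis, so the density of $Y(\Gamma)$ is $\#\Gamma$ when $\Gamma$ is infinite. In both $Y(\Gamma)$ and $F(\Gamma)$, finitely supported vectors are dense, and the norm of a function is the supremum of the norms of its restrictions to finite sets.

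\begin{lem}\label{NotHilbert}
If $\Gamma$ is infinite then $Y(\Gamma)$ is not isomorphic to a Hilbert space.
\end{lem}
\begin{proof}
Let $y$ have $n$ non-zero coordinates, each equal to $\pm n^{-1/2}$. For any $z$ we have $1=\ip yy\le|y-z|+n^{-1/2}\|z\|_1$, so $K_j(y)^2\ge(1+M_j^2/n)^{-1}$. Hence $\|y\|\to\infty$ as $n\to\infty$, whatever the signs. By the parallelogram law, this is impossible for a norm equivalent to a Hilbertian one.
\end{proof}

A \emph{chain} is a sequence $z=(z_j)_{j\ge0}$ of summable functions with $z_0=0$. When we work in $F(\Gamma)$ we also require $z_j$ to have height at most $j$. The \emph{energy} of a chain is
$$
e(z)=\Big(\sum_{j\ge1}2^j|z_j-z_{j-1}|^2\Big)^{1/2}.
$$
If $|y-z_j|\to0$, then Minkowski's inequality and the estimate $|y-z_j|\le\sum_{k\ge1}|z_{j+k}-z_{j+k-1}|$ give
\begin{equation}\label{Hardy}
\tfrac13e(z)\le\Big(\sum_{j\ge0}2^j|y-z_j|^2\Big)^{1/2}\le3e(z).
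\end{equation}

\begin{lem}\label{Chain}
The following hold in both $Y(\Gamma)$ and $F(\Gamma)$.
\begin{enumerate}
\item If $\|y\|\le1$, there is a chain of vectors dominated by $y$ such that $\|z_j\|_1\le M_j$ for $j\ge1$ and $\sum_{j\ge0}2^j|y-z_j|^2\le1$.
\item Let $y$ be square-summable and let $a\ge1$. If there is a chain such that $\|z_j\|_1\le M_j^+$ for $j\ge1$ and $\sum_{j\ge0}2^j|y-z_j|^2\le a^2$, then $\|y\|\le3a$.
\end{enumerate}
\end{lem}
\begin{proof}
We treat $F(\Gamma)$. The argument for $Y(\Gamma)$ is the same with a single component.

(1) For $j\ge1$ and $s\le j$, let the $s^{\rm th}$ component of $z_j$ attain the infimum defining $K_j(y_s)$. Let the other components be zero. Then
$$
|y-z_j|^2\le\sum_sK_j(y_s)^2+\sum_{s>j}|y_s|^2 ,
$$
and summing against $2^j$ gives at most $\|y\|^2$. Also
$$
\|z_j\|_1\le M_j\sum_{s\le j}K_j(y_s)\le M_j(j+1)^{1/2}2^{-j/2}\le M_j.
$$

(2) For $j\ge0$ we have $\sum_sK_{j+1}(y_s)^2\le|y-z_j|^2+4^{-j-1}$. Together with $|y|\le a$, this gives $\sum_s\|y_s\|^2\le4a^2$. For $s\ge1$ we have $|y_s|\le|y-z_{s-1}|$, so that $\sum_s2^s|y_s|^2\le3a^2$.
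\end{proof}

\section{Approximation of positive contractions}

In this section we approximate a positive contraction, entry by entry, by one that is bounded on $\ell_1$. It is essential that the bound does not depend on the size of the matrix.

\begin{lem}\label{Weak}
For every $\varepsilon>0$ there is $L_0(\varepsilon)$ with the following property. For every $n$ and every positive contraction $A$ on $\reals^n$, there is a positive contraction $B$ with $\|B\|_{1\to1}\le L_0(\varepsilon)$ and $\max_{i,k}|A_{ik}-B_{ik}|\le\varepsilon$.
\end{lem}
\begin{proof}
Choose an integer $q\ge2$ with $2q^{-1/2}+2q^{-1}\le\varepsilon$, and put $\rho=q^q$. By the Weierstrass theorem there is a polynomial $p(x)=\sum p_lx^l$ such that
$$
0\le p(x)\le1\quad\text{and}\quad xp(x)\ge\max(x,0)-q^{-1}\qquad(|x|\le\rho).
$$
Let $L_0=\sum|p_l|\rho^l$. The positive contractions with $\|B\|_{1\to1}\le L_0$ form a compact convex set. By the minimax theorem it is therefore enough, given a symmetric matrix $\mu$ with $\sum|\mu_{ik}|\le1$, to find such a $B$ with $\tr\mu(A-B)\le\varepsilon$.

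Put $d_i=\sum_k|\mu_{ik}|$. Let $\mu'$ consist of those entries $\mu_{ik}$ for which $d_k<d_i/q$. The entries in row $i$ of $\mu'$ are bounded by $d_i/q$ and have absolute sum at most $d_i$, so this row has Euclidean norm at most $q^{-1/2}d_i$. Hence $\mu'$ has trace norm at most $q^{-1/2}$. We remove $\mu'$ and its transpose from $\mu$.

For $d_i>0$ put $l(i)=\lfloor\log_qd_i\rfloor$. Each surviving non-zero entry satisfies $|l(i)-l(k)|\le1$. There are $q$ partitions of $\mathbb Z$ into intervals of $q$ consecutive integers, and at most one of them separates $l(i)$ from $l(k)$. So, for one of these partitions, the entries whose indices are separated have absolute sum at most $q^{-1}$. Remove these too, and call the resulting symmetric matrix $\nu$. The trace norm of $\mu-\nu$ is at most $2q^{-1/2}+q^{-1}$.

The matrix $\nu$ is block diagonal, and for each block there is $t>0$ such that $t\le d_i\le\rho t$ for all its indices. On this block, $\nu/t$ has norm at most $\rho$ on both $\ell_1$ and $\ell_2$. Define $B=p(\nu/t)$ on each block, and $B=0$ on the indices with $d_i=0$. Then $B$ is a positive contraction and $\|B\|_{1\to1}\le L_0$. If $\nu_+$ is the positive part of $\nu$, our choice of $p$ gives
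$$
\tr\nu B\ge\tr\nu_+-q^{-1}\sum_id_i\ge\tr\nu A-q^{-1}.
$$
Since $\|A-B\|_{2\to2}\le1$, we obtain $\tr\mu(A-B)\le2q^{-1/2}+2q^{-1}$.
\end{proof}

We shall also need to compare $Au$ with $Bu$ in the direction of $Bu$. This does not follow from the lemma, since $\|Bu\|_1$ may be much larger than $1/\varepsilon$. It can be arranged by a familiar averaging argument of Banach--Saks type.

\begin{prop}\label{Strong}
For every $\varepsilon>0$ there is $L(\varepsilon)$ with the following property. For every $n$ and every positive contraction $A$ on $\reals^n$, there is a positive contraction $B$ with $\|B\|_{1\to1}\le L(\varepsilon)$ such that, for all $u,v\in\reals^n$,
\begin{align}
|\ip{(A-B)u}v|&\le\varepsilon\|u\|_1\|v\|_1,\label{Acc1}\\
|Bu|^2&\le\ip{Au}{Bu}+\varepsilon\|u\|_1^2.\label{Acc2}
\end{align}
\end{prop}
\begin{proof}
Choose an integer $m\ge2/\varepsilon$ and put $\theta=1/m$. Let $G_0$ be given by Lemma~\ref{Weak} with accuracy $\theta$. Suppose that $G_l$ has been defined, together with a bound $b_l\ge1$ for $\|G_l\|_{1\to1}$ depending only on $m$ and $l$. Let $H_l$ be given by Lemma~\ref{Weak} with accuracy $\theta/b_l$, and put
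$$
G_{l+1}=(1-\theta)G_l+\theta H_l .
$$
Finally let $B=m^{-2}\sum_{l<m^2}G_l$. This is a positive contraction, its norm on $\ell_1$ is bounded in terms of $m$, and it satisfies \eqref{Acc1}.

If $\|u\|_1\le1$ then $\ip{(H_l-A)u}{G_lu}\le\theta$ and $|(H_l-G_l)u|\le1$. Hence
$$
|G_{l+1}u|^2-|G_lu|^2\le2\theta\big(\ip{Au}{G_lu}-|G_lu|^2\big)+3\theta^2 .
$$
Sum over $l<m^2$. The left-hand sides add up to at least $-1$, so
$$
m^{-2}\sum_{l<m^2}\big(|G_lu|^2-\ip{Au}{G_lu}\big)\le2/m .
$$
The expression in brackets is a convex function of $G_l$, and \eqref{Acc2} follows.
\end{proof}

\section{A dilation, and the choice of parameters}\label{Dilation}

Let $B_1,\dots,B_r$ be positive contractions on $H=\reals^n$, and put
$$
C_j=I-B_j,\qquad S_j=(I-C_j^2)^{1/2}.
$$
We index the components of $H^{j+1}$ by $0,\dots,j$, and regard $H^j$ as a subspace of $H^{j+1}$ by appending a zero. Define $\Phi_j:H^{j+1}\to H$ and $\Psi_j,N_j,J_j:H\to H^{j+1}$, starting from $\Phi_0=J_0=I$ and $N_0=0$, by
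\begin{align*}
\Phi_j(c,u)&=C_j\Phi_{j-1}c+S_ju,&\Psi_ju&=(-\Phi_{j-1}^*S_ju,\ C_ju),\\
N_j&=N_{j-1}C_j+\Psi_jS_j,&J_j&=\Phi_j^*-N_j .
\end{align*}
The operators $\Phi_j$ and $\Psi_j$ come from iterating the usual unitary dilation of a contraction \cite{H}. The obvious right inverse $\Phi_j^*$ of $\Phi_j$ differs from $\Phi_{j-1}^*$ by a term of size $S_j$, which is comparable to $B_j^{1/2}$ and is too large for our purposes. The correction $N_j$ reduces this to $B_j$.

\begin{lem}\label{Algebra}
For $1\le j\le r$:
\begin{enumerate}
\item $\Phi_j\Phi_j^*=I$, and $\Phi_jc=C_j\Phi_{j-1}c$ for $c\in H^j$;
\item $\Phi_jJ_j=I$ and $\|J_j\|_{2\to2}\le2$;
\item $|J_ju-J_{j-1}u|\le2|B_ju|$ for all $u\in H$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\Phi_j^*u=(\Phi_{j-1}^*C_ju,S_ju)$, so (1) follows by induction. It follows in turn that $\Psi_j$ is an isometry. Since $C_j$ and $S_j$ commute, $\Phi_j\Psi_j=0$, and by induction $\Phi_jN_j=0$. The identity $\Phi_{j-1}N_{j-1}=0$ shows that $N_{j-1}$ and $\Psi_j$ have orthogonal ranges. Thus
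$$
N_j^*N_j=C_jN_{j-1}^*N_{j-1}C_j+S_j^2,
$$
and every $N_j$ is a contraction. This proves (2).

For (3), note that $C_j-I+S_j^2=C_jB_j$, so that
$$
(\Phi_j^*-\Phi_{j-1}^*-\Psi_jS_j)u=(\Phi_{j-1}^*C_jB_ju,\ S_jB_ju)=\Phi_j^*B_ju .
$$
Hence $J_j-J_{j-1}=(\Phi_j^*+N_{j-1})B_j$.
\end{proof}

\begin{lem}\label{Local}
Given $L_1,\dots,L_j$, there is $\Lambda=\Lambda(L_1,\dots,L_j)$, independent of $n$, with the following property. If $\|B_k\|_{1\to1}\le L_k$ for $k\le j$, then there are $\Phi_j':H^{j+1}\to H$ and $J_j':H\to H^{j+1}$ with
$$
\|\Phi_j-\Phi_j'\|_{2\to2},\ \|J_j-J_j'\|_{2\to2}\le2^{-j},\qquad\|\Phi_j'\|_{1\to1},\ \|J_j'\|_{1\to1}\le\Lambda .
$$
\end{lem}
\begin{proof}
Each of the $j+1$ blocks of $\Phi_j$ and of $J_j$ is a fixed non-commutative polynomial in the contractions $B_k$ and $S_k$ $(k\le j)$. Replace every $S_k$ by $p(B_k)$, where $p$ is a polynomial approximating $(2t-t^2)^{1/2}$ uniformly on $[0,1]$. The accuracy required of $p$ depends only on $j$.
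\end{proof}

We can now complete the definition of our spaces. With $L(\cdot)$ as in Proposition~\ref{Strong}, put
$$
\varepsilon_j=4^{-j}M_j^{-2},\qquad\Lambda_j=\Lambda\big(L(\varepsilon_1),\dots,L(\varepsilon_j)\big).
$$

\begin{assump}\label{Growth2}
For all $j\ge1$ we have $M_j^+\ge\Lambda_jM_j$.
\end{assump}

Since $\Lambda_j$ depends only on $M_1,\dots,M_j$, a sequence satisfying Assumptions \ref{Growth} and \ref{Growth2} can be chosen recursively. We fix one for the rest of the paper.

\section{Finite-dimensional subspaces}

Throughout this section $H=\reals^n$ is identified with the span of the first $n$ unit vectors of $Y(\nats)$. We fix a subspace $E$ of $H$ and write $P$ for the orthogonal projection onto $E$. Choose $r\ge1$ with $M_r^2\ge n(r+1)$, so that
\begin{equation}\label{Top}
\|x\|_1\le M_r|x|\qquad(x\in H^{r+1}).
\end{equation}
In particular, if $y$ is a vector of norm at most $1$ in $H$ or $H^{r+1}$, we may modify the chain of Lemma~\ref{Chain}(1) so that $z_j=y$ for $j\ge r$. We call the result a \emph{standard chain} for $y$. It satisfies $\|z_j\|_1\le M_j$ and $|z_j|\le1$, and $e(z)\le3$ by \eqref{Hardy}.

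We define positive contractions by downward recursion. Put $A_r=B_{r+1}=I-P$. For $j=r,\dots,1$, let $B_j$ be obtained by applying Proposition~\ref{Strong} to $A_j$ with $\varepsilon=\varepsilon_j$, and put
$$
C_j=I-B_j,\qquad A_{j-1}=I-C_j^2=2B_j-B_j^2 .
$$
Write $a_j(u)=\ip{A_ju}u$. Then, for $1\le j\le r$,
\begin{equation}\label{Step}
\ip{B_ju}u=\tfrac12a_{j-1}(u)+\tfrac12|B_ju|^2,\qquad|A_ju|\le2|B_{j+1}u| .
\end{equation}
The recursion is a discrete Riccati equation, and $2^ja_j$ will serve as a Lyapunov function. The first of our two estimates says that a standard chain for an element of $E$ nearly solves $z_j=C_jz_{j-1}$.

\begin{prop}\label{Forward}
If $y\in E$, $\|y\|\le1$ and $z$ is a standard chain for $y$, then
$$
\Big(\sum_{j=1}^r2^j|B_jz_{j-1}|^2\Big)^{1/2}\le13 .
$$
\end{prop}
\begin{proof}
Fix $1\le j\le r$, and put $u=z_{j-1}$ and $\delta=z_j-z_{j-1}$. Then $\|u\|_1\le M_j$ and $\|\delta\|_1\le2M_j$. Since $A_j\ge0$, we have $a_j(u)\le a_j(z_j)-2\ip{A_ju}\delta$. Two applications of \eqref{Acc1} now give
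$$
\ip{B_ju}u\le a_j(z_j)+2|B_ju|\,|\delta|+5\cdot4^{-j}.
$$
Using \eqref{Step} and $2|B_ju|\,|\delta|\le\frac14|B_ju|^2+4|\delta|^2$, we obtain
$$
2^{j-1}a_{j-1}(z_{j-1})+\tfrac142^j|B_jz_{j-1}|^2\le2^ja_j(z_j)+4\cdot2^j|\delta|^2+5\cdot2^{-j}.
$$
Sum over $j$. The terms involving $a_j$ telescope, with $a_0(z_0)=0$ and $a_r(z_r)=|(I-P)y|^2=0$. Hence
$$
\sum_{j=1}^r2^j|B_jz_{j-1}|^2\le16e(z)^2+20\le164 .\qedhere
$$
\end{proof}

The second estimate is a converse: an approximate solution of the recursion yields an element of $E$ whose norm is under control.

\begin{prop}\label{Backward}
Let $w_0=0$ and let $w_1,\dots,w_r\in H$ satisfy $\|w_j\|_1\le M_j^+$ and $|w_r|\le1$. Put $\xi_j=w_j-C_jw_{j-1}$, and suppose that $\sum_{j=1}^r2^j|\xi_j|^2\le a^2$, where $a\ge1$. Then $\|Pw_r\|\le72a$.
\end{prop}
\begin{proof}
Fix $1\le j\le r$ and put $u=w_{j-1}$, so that $\|u\|_1\le M_j$. By \eqref{Acc1}, \eqref{Acc2}, the inequality $A_j\le I$ and \eqref{Step},
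\begin{align*}
a_j(C_ju)&=a_j(u)-2\ip{A_ju}{B_ju}+a_j(B_ju)\\
&\le\ip{B_ju}u-|B_ju|^2+3\cdot4^{-j}\\
&=\tfrac12a_{j-1}(u)-\tfrac12|B_ju|^2+3\cdot4^{-j}.
\end{align*}
Moreover, by the second part of \eqref{Step},
$$
a_j(w_j)=a_j(C_ju)+2\ip{A_jw_j}{\xi_j}-a_j(\xi_j)\le a_j(C_ju)+4|B_{j+1}w_j|\,|\xi_j| .
$$
Combining these, we have
$$
2^ja_j(w_j)+\tfrac122^j|B_jw_{j-1}|^2\le2^{j-1}a_{j-1}(w_{j-1})+4\cdot2^j|B_{j+1}w_j|\,|\xi_j|+3\cdot2^{-j}.
$$
Put $D^2=\sum_{j=1}^{r+1}2^j|B_jw_{j-1}|^2$, and note that $2^ra_r(w_r)=\frac122^{r+1}|B_{r+1}w_r|^2$. Summing over $1\le j\le r$ and using the Cauchy--Schwarz inequality, we find that $\frac12D^2\le2\sqrt2\,Da+3$. Hence $D\le7a$.

Extend the chain by setting $w_j=Pw_r$ for $j>r$. By \eqref{Top} it still satisfies $\|w_j\|_1\le M_j^+$. Its increments are $\xi_j-B_jw_{j-1}$ for $j\le r$ and $-B_{r+1}w_r$ for $j=r+1$, so $e(w)\le a+D\le8a$. The conclusion follows from \eqref{Hardy} and Lemma~\ref{Chain}(2).
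\end{proof}

\begin{thm}\label{Finite}
For every $n$ and every subspace $E$ of $\reals^n\subset Y(\nats)$, there are operators $J:E\to F(\nats)$ and $R:F(\nats)\to E$ such that $RJ=I_E$ and
\begin{equation}\label{Bounds}
\|J\|\le500,\qquad\|R\|\le500,\qquad|Jy|\le2|y|,\qquad|Rc|\le|c| .
\end{equation}
\end{thm}
\begin{proof}
Apply the construction of Section~\ref{Dilation} to the matrices $B_1,\dots,B_r$ defined above, and identify $H^{r+1}$ with a coordinate subspace of $F(\nats)$. Let $J$ be the restriction of $J_r$ to $E$. Let $R$ be the coordinate projection onto $H^{r+1}$ followed by $P\Phi_r$. Lemma~\ref{Algebra} gives $RJ=I_E$ and the two Euclidean estimates.

To bound $J$, let $y\in E$ with $\|y\|\le1$, and take a standard chain $z$ for $y$. Put $x_0=0$, $x_j=J_j'z_j$ for $1\le j<r$, and $x_j=Jy$ for $j\ge r$. Then $x_j$ has height at most $j$. Also $\|x_j\|_1\le M_j^+$, by Assumption~\ref{Growth2} when $j<r$ and by \eqref{Top} when $j\ge r$. For $j\le r$ we have $|x_j-J_jz_j|\le2^{-j}$, so Lemma~\ref{Algebra} yields
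$$
|x_j-x_{j-1}|\le2|z_j-z_{j-1}|+2|B_jz_{j-1}|+3\cdot2^{-j}.
$$
By Proposition~\ref{Forward}, $e(x)\le6+26+3=35$. Now \eqref{Hardy} and Lemma~\ref{Chain}(2) give $\|Jy\|\le315$.

To bound $R$, let $c\in H^{r+1}$ have norm at most $1$ in $F(\nats)$, and take a standard chain $x$ for $c$. Put $w_0=0$, $w_j=\Phi_j'x_j$ for $1\le j<r$, and $w_r=\Phi_rc$. As before, $\|w_j\|_1\le M_j^+$ and $|w_j-\Phi_jx_j|\le2^{-j}$. Since $x_{j-1}$ has height at most $j-1$, Lemma~\ref{Algebra}(1) gives $C_j\Phi_{j-1}x_{j-1}=\Phi_jx_{j-1}$. Hence
$$
|w_j-C_jw_{j-1}|\le|x_j-x_{j-1}|+3\cdot2^{-j}.
$$
Proposition~\ref{Backward} applies with $a=6$, and shows that $\|Rc\|\le432$.
\end{proof}

\section{Arbitrary subspaces}

From now on $\Gamma$ is infinite. We first remove the restriction to finite dimensions.

\begin{prop}\label{Infinite}
For every subspace $E$ of $Y(\Gamma)$ there are operators $J:E\to F(\Gamma)$ and $R:F(\Gamma)\to E$ satisfying $RJ=I_E$ and \eqref{Bounds}.
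\end{prop}
\begin{proof}
Consider the directed set of pairs $\alpha=(G,k)$, where $G$ is a finite-dimensional subspace of $E$ and $k\ge2$ is an integer. Let $\mathcal U$ be an ultrafilter containing its tails. For each $\alpha$, choose a coordinate projection $\pi_\alpha$ onto a finite subset of $\Gamma$ such that $\|y-\pi_\alpha y\|\le\|y\|/k$ for $y\in G$. Theorem~\ref{Finite} provides operators $J_\alpha:\pi_\alpha G\to F(\nats)$ and $R_\alpha:F(\nats)\to\pi_\alpha G$.

Let $\Omega$ be the ultrapower of the set $\nats$ along $\mathcal U$, and fix a representative $(\omega_\alpha)$ of each $\omega\in\Omega$. Distinct elements of $\Omega$ have distinct representatives for almost all $\alpha$. For $y\in E$ define
$$
(Jy)(\omega,s)=\lim_{\mathcal U}(J_\alpha\pi_\alpha y)(\omega_\alpha,s).
$$
By considering restrictions to finite sets, we see that $J$ maps $E$ into $F(\Omega)$ and satisfies \eqref{Bounds}.

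If $c\in F(\Omega)$ is finitely supported, let $c_\alpha\in F(\nats)$ be obtained from it by replacing each $\omega$ with $\omega_\alpha$. For almost all $\alpha$, this has the same two norms as $c$. Define $Rc$ to be the weak limit of $R_\alpha c_\alpha$ along $\mathcal U$, which exists by reflexivity. It lies in $E$, because the distance from $R_\alpha c_\alpha$ to $E$ tends to $0$. The operator $R$ satisfies \eqref{Bounds}, and extends to $F(\Omega)$ by continuity.

Let $y\in E$ and $\varepsilon>0$. By Lemma~\ref{Chain}(1), there is $N$, independent of $\alpha$, such that $J_\alpha\pi_\alpha y$ is within Euclidean distance $\varepsilon$ of a vector of height at most $N$ with at most $N$ non-zero coordinates. Enumerate these coordinates and pass to the limit along $\mathcal U$. We obtain a finitely supported $c\in F(\Omega)$ with
$$
\lim_{\mathcal U}|J_\alpha\pi_\alpha y-c_\alpha|\le\varepsilon .
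$$
This implies that $|Jy-c|\le\varepsilon$. Applying the Euclidean contractions $R_\alpha$, we also get $|y-Rc|\le\varepsilon$. Hence $|RJy-y|\le2\varepsilon$, and so $RJ=I_E$.

Finally, the vectors of $J(E)$ involve at most $\#\Gamma$ points of $\Omega$. After discarding or adding unused points, we may replace $\Omega$ by $\Gamma$.
\end{proof}

\begin{lem}\label{Embed}
There is a bounded operator $\iota:F(\Gamma)\to Y(\Gamma)$ that preserves the Euclidean norm and whose Euclidean adjoint $\iota^*$ is bounded from $Y(\Gamma)$ to $F(\Gamma)$.
\end{lem}
\begin{proof}
Put $M_0=1$. Choose disjoint sets $\Delta_{\gamma,s}\subset\Gamma$ with $\#\Delta_{\gamma,s}=M_s^2$, and let $\iota c$ take the value $c_s(\gamma)/M_s$ on $\Delta_{\gamma,s}$ and $0$ elsewhere.

If $x$ is a chain for $c$ as in Lemma~\ref{Chain}(1), then $\|\iota x_j\|_1\le M_j^2\le M_j^+$. So $\iota$ is bounded, by Lemma~\ref{Chain}(2).

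If $z$ is a chain for $y\in Y(\Gamma)$ as in Lemma~\ref{Chain}(1), let $x_j$ be obtained from $\iota^*z_j$ by deleting the components with $s>j$. Then $\|x_j\|_1\le M_j$ and $|\iota^*z_j-x_j|\le M_j/M_{j+1}\le2^{-j-1}$. So $\iota^*$ is bounded too.
\end{proof}

The next lemma is a form of Pe\l czy\'nski's decomposition method \cite{P}.

\begin{lem}\label{Shift}
Let $Q$ be a bounded projection on $Y(\Gamma)$ that is also bounded for the Euclidean norm. Then $QY(\Gamma)\oplus F(\Gamma)\cong F(\Gamma)$.
\end{lem}
\begin{proof}
Let $Y_s$ be $Y(\Gamma)$ with the equivalent norm $(\|y\|^2+2^s|y|^2)^{1/2}$. Then $F(\Gamma)=(\bigoplus_{s\ge0}Y_s)_{\ell_2}$, and $Q$ is bounded on $Y_s$ uniformly in $s$. Hence $W=(\bigoplus_{s\ge0}QY_s)_{\ell_2}$ is complemented in $F(\Gamma)$. The norms of $Y_s$ and $Y_{s+1}$ differ by a factor of at most $\sqrt2$. Shifting the index therefore gives $W\cong QY_0\oplus W$.
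\end{proof}

\begin{thm}\label{Absorb}
For every subspace $E$ of $Y(\Gamma)$ we have $E\oplus Y(\Gamma)\cong Y(\Gamma)$.
\end{thm}
\begin{proof}
First apply Lemma~\ref{Shift} to $Q=I-\iota\iota^*$. This gives
$$
Y(\Gamma)\cong QY(\Gamma)\oplus F(\Gamma)\cong F(\Gamma).
$$
Next take $J$ and $R$ from Proposition~\ref{Infinite}. The operator $\iota JR\iota^*$ is a projection on $Y(\Gamma)$, bounded for both norms, and its range $\iota J(E)$ is isomorphic to $E$. A second application of Lemma~\ref{Shift} completes the proof.
\end{proof}

Together with Lemma~\ref{NotHilbert}, this gives our result on unconditional structure.

\begin{cor}
The space $Y(\nats)$ is reflexive, has a symmetric basis, and is not isomorphic to $\ell_2$. Each of its subspaces is isomorphic to a complemented subspace of $Y(\nats)$, and so has local unconditional structure.
\end{cor}

\section{Homogeneity}

By Theorem~\ref{Absorb}, a subspace $E$ of $Y(\Gamma)$ that contains a complemented copy of $Y(\Gamma)$ is isomorphic to $Y(\Gamma)$. Indeed, we then have $E\cong E_0\oplus Y(\Gamma)$, with $E_0$ a subspace of $Y(\Gamma)$. It remains to find such copies.

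\begin{lem}\label{Disjoint}
Let $(u_\beta)_{\beta\in\Delta}$ be disjointly supported vectors of $Y(\Gamma)$ with $\|u_\beta\|\le1$ and $\|u_\beta\|_\infty\ge\delta>0$. Then $Ua=\sum_\beta a(\beta)u_\beta$ defines a bounded operator $Y(\Delta)\to Y(\Gamma)$, which has a left inverse of norm at most $1/\delta$.
\end{lem}
\begin{proof}
Let $\|a\|\le1$. Take chains $(a_j)$ for $a$ and $(u_{\beta,j})$ for $u_\beta$ as in Lemma~\ref{Chain}(1), and put $z_j=\sum_\beta a_j(\beta)u_{\beta,j}$. Then $\|z_j\|_1\le M_j^2$. By disjointness and domination,
$$
|Ua-z_j|\le|a-a_j|+\Big(\sum_\beta a(\beta)^2|u_\beta-u_{\beta,j}|^2\Big)^{1/2}.
$$
Thus $\sum2^j|Ua-z_j|^2\le4$, and $\|Ua\|\le6$ by Lemma~\ref{Chain}(2). Choose $\gamma_\beta$ with $|u_\beta(\gamma_\beta)|\ge\delta$. Then $y\mapsto(y(\gamma_\beta)/u_\beta(\gamma_\beta))_\beta$ is the required left inverse.
\end{proof}

\begin{prop}\label{Noncompact}
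Let $E$ be a subspace of $Y(\nats)$ whose inclusion into $\ell_2$ is not compact. Then $E\cong Y(\nats)$.
\end{prop}
\begin{proof}
By reflexivity, there are $\eta>0$ and a weakly null sequence $(y_k)$ in the unit ball of $E$ with $|y_k|\ge\eta$. Choose $j\ge1$ with $2^{-j/2}\le\eta/2$. Lemma~\ref{Chain}(1) gives
$$
|y_k|^2\le\tfrac12\eta|y_k|+M_j\|y_k\|_\infty,
$$
so that $\|y_k\|_\infty\ge2\delta$, where $\delta=\eta^2/(4M_j)$. After passing to a subsequence, we can find restrictions $u_k$ of $y_k$ to disjoint sets such that $\sum\|y_k-u_k\|<\delta$.

Let $U$ be the operator of Lemma~\ref{Disjoint} and let $V$ be its left inverse. The operator $U'a=\sum a(k)y_k$ maps $Y(\nats)$ into $E$ and satisfies $\|U'-U\|<\delta$. Hence $VU'$ is invertible, and $E$ contains a complemented copy of $Y(\nats)$.
\end{proof}

\begin{thm}\label{Homog}
Let $\kappa$ be a cardinal of uncountable cofinality. Every subspace of $Y(\kappa)$ of density $\kappa$ is isomorphic to $Y(\kappa)$. In particular, $Y(\omega_1)$ is isomorphic to each of its non-separable subspaces, but not to a Hilbert space.
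\end{thm}
\begin{proof}
Let $E$ be such a subspace, and let $\Delta\subset\kappa$ have cardinality less than $\kappa$. If the coordinate functionals indexed by $\Delta$ separated the points of the reflexive space $E$, their span would be norm dense in $E^*$. Then $E^*$, and hence $E$, would have density less than $\kappa$. So some non-zero vector of $E$ vanishes on $\Delta$.

Since supports are countable, transfinite recursion now yields $\kappa$ disjointly supported unit vectors $u_\beta$ in $E$. Since $\kappa$ has uncountable cofinality, there is $\delta>0$ such that $\|u_\beta\|_\infty\ge\delta$ for $\kappa$ values of $\beta$. By Lemma~\ref{Disjoint}, these vectors span a complemented copy of $Y(\kappa)$ in $E$. Theorem~\ref{Absorb} gives $E\cong Y(\kappa)$, and Lemma~\ref{NotHilbert} gives the last assertion.
\end{proof}

\section{Concluding Remarks}

\subsection{Hilbertian and complemented subspaces}
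The space $Y(\omega_1)$ contains $\ell_2$: it is isomorphic to $F(\omega_1)$, where one unit vector from each component spans such a subspace. By Theorem~\ref{Homog} it does not contain $\ell_2(\omega_1)$. So the step of the separable argument that produces a Hilbertian subspace has no analogue producing one of full density.

The words ``isomorphic to'' cannot be omitted from the statement that every subspace of $Y(\Gamma)$ is isomorphic to a complemented subspace. By the theorem of Lindenstrauss and Tzafriri \cite{LT}, a space in which every subspace is complemented is isomorphic to a Hilbert space.

\subsection{Quotients}
By reflexivity our results may be dualized. Every quotient $Z$ of $Y(\Gamma)^*$ satisfies $Z\oplus Y(\Gamma)^*\cong Y(\Gamma)^*$, and $Y(\omega_1)^*$ is isomorphic to each of its non-separable quotients.

\subsection{Open problems}
Proposition~\ref{Noncompact} provides symmetric bases for many subspaces of $Y(\nats)$. For the others we know only that they are isomorphic to complemented subspaces of a space with such a basis. An affirmative answer to the next problem would settle the question recorded in \cite{KT1}.

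\begin{prob}
Does every subspace of $Y(\nats)$ have an unconditional basis?
\end{prob}

The pigeonhole argument in Theorem~\ref{Homog} needs uncountable cofinality. By the solution of Banach's problem, it cannot be avoided when $\kappa=\aleph_0$.

\begin{prob}
Is every homogeneous Banach space of density $\aleph_\omega$ isomorphic to a Hilbert space?
\end{prob}

Finally, Proposition~\ref{Strong} forces our sequence $(M_j)$ to grow extremely fast, and we do not know how much of this growth is necessary.

\begin{prob}
Does every subspace of the Orlicz sequence space of Casazza and Kalton \cite{CK} have local unconditional structure?
\end{prob}

\end{document}
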